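\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\title[Glauber-Kawasaki dynamics with fixed rates]{Phase coexistence and interface fluctuations in Glauber-Kawasaki dynamics with fixed rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Glauber + Kawasaki dynamics on $\Z^2$ when the ratio of the exchange rate to the flip rate is held fixed. We prove that, at low temperature and small exchange rate, this irreversible dynamics has two ordered steady states. An interface between them, in a direction bounded away from the lattice axes, stays thin, and its height converges under diffusive scaling to the one dimensional stochastic heat equation with renormalized coefficients. A droplet of diameter $n$ of one phase inside the other disappears in time $O(n^2)$.

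The results hold for every small, monotone, finite range perturbation of the zero temperature Glauber dynamics which is invariant under spin flip combined with point reflection. In particular, the isotropic majority vote model on $\Z^2$ is not ergodic at small noise. The proof is an induction on scales, and requires no prior information on the invariant measures.
\end{abstract}

\maketitle

\section{Introduction}

In Glauber + Kawasaki dynamics, spins flip at rates which depend on their neighbors, and neighboring spins are exchanged at a constant rate. The superposition of the two mechanisms is in general not reversible, and its steady states are unknown. It is a standard model for the formation and motion of interfaces away from equilibrium.

The rigorous theory of these interfaces assumes that exchanges are much faster than flips. With lattice spacing $1/N$, exchange rate $N^2$ and flip rate $K$, the density follows a reaction-diffusion equation when $K$ is fixed \cite{DFL}. Interfaces move by mean curvature when $K$ diverges slowly enough \cite{Bo,KS,FT}. Funaki, Landim and Sethuraman \cite{FLS} found the fluctuations of a flat interface for $K=O(\sqrt{\log N})$; in the plane they are given by a stochastic heat equation. Some powers of $N$ are discussed heuristically in \cite{F}. In all these works $K/N^2\to0$. Thus the microscopic dynamics changes with the scale of observation, in such a way that the local state is asymptotically a product measure.

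Behind these results lies a question about a single, fixed dynamics, that is, about $K$ proportional to $N^2$. Does it have two phases, and how does an interface between them behave? Simulations show an Ising type transition for slow exchanges \cite{GGML}, and also for the closely related majority vote model \cite{O}, as predicted in \cite{GJH}. To our knowledge, even the existence of two steady states has remained unproved for both models.

The two classical methods do not apply. The Peierls argument needs a Gibbs measure, and the recent work on phase ordering and droplets in \cite{GS,GG} also concerns the reversible Ising dynamics. Toom's theorem \cite{T} and its developments \cite{BrG,SST,CL} give stability under noise which may favor one sign. The zero temperature Glauber dynamics has no such stability, since the Ising model in a field has only one phase. Here a droplet is removed only by its curvature. This effect tends to zero with the size of the droplet, while the perturbation does not. Non-ergodicity of the noisy majority vote process has been obtained on trees, see \cite{DH}, where this difficulty is absent.

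We answer the question in the plane, at low temperature and for slow exchanges. Theorem \ref{mt1} gives two ordered steady states. Theorem \ref{mt2} shows that an interface of length $N$ fluctuates on the scale $\sqrt N$ according to
\[
\partial_tZ=a\,\partial_u^2Z+\sqrt b\,\dot W .
\]
This is the equation found in \cite{FLS}, but now the displacement is much larger than the width of the interface, and the constants $a,b$ receive contributions from all scales. Theorem \ref{mt3} bounds the lifetime of a droplet by the square of its diameter. We do not treat fast exchanges, higher dimensions, or interfaces parallel to an axis.

To describe the proof, suppose that up to time $\ell^2$ the interface follows the stochastic heat equation with an error which is smaller than $\sqrt\ell$ by a small power of $\ell$. Iterating this statement loses accuracy, and four facts are used to recover it. (1) Two interfaces at distance much less than $\sqrt\ell$, driven by the same clocks, merge exactly. Hence the mean of the error may be computed under the Gaussian law, up to a term of smaller order. This serves as our Boltzmann-Gibbs principle. (2) By symmetry, this mean vanishes for affine profiles. To leading order it is a multiple of the curvature, and it is absorbed by changing $a$. (3) A thin portion of the interface invades a thick one faster than diffusively, whatever the thick portion contains. This rules out the growth of a disordered layer. (4) Two opposite curved interfaces erase any droplet between them. This keeps the two phases stable, which in turn allows the interface estimates to be restarted. The induction begins at zero temperature, where an interface is a symmetric exclusion process.

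Several ingredients come from earlier work. The role of symmetry in keeping flat interfaces at rest is explained in \cite{BeG}. The zero temperature interface is analyzed in \cite{Sp,LST}. Coupling two interfaces through the area between them is familiar from mixing times \cite{La}. The separation of sparse faults goes back to \cite{GR,BrG}, and scale dependent diffusion constants are used in \cite{BK}.

Section \ref{sec2} contains the model and the results, and Section \ref{sec3} sets up the induction. The inductive step occupies Sections \ref{sec4} to \ref{sec7}. The theorems are deduced in Section \ref{sec8}. The Appendix treats the zero temperature dynamics.

\section{Notation and results}\label{sec2}

Let $\Omega=\{-1,1\}^{\Z^2}$, with the coordinatewise order, and write $\pm$ for the two constant configurations. Denote by $L^G$ the generator of the zero temperature Glauber dynamics. At rate one, each spin takes the sign of the sum of its four neighbors, and ties are broken by a fair coin.

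Fix $R\ge1$. A \emph{local map} is an order preserving map $\psi\colon\Omega\to\Omega$ which reads and changes only the spins within distance $R$ of the origin. Let $\psi_z$ be its translate to $z$. For a probability measure $\pi$ on local maps and $\eps\in[0,1]$, consider the generator
\begin{equation}\label{gen}
(LF)(\sigma)=(L^GF)(\sigma)+\eps\sum_{z\in\Z^2}\sum_\psi\pi(\psi)\,\{F(\psi_z\sigma)-F(\sigma)\}.
\end{equation}
Let $(\mathsf S\sigma)(z)=-\sigma(-z)$. We assume throughout that $\pi$ is \emph{balanced}, meaning that it is invariant under $\psi\mapsto\mathsf S\psi\mathsf S$.

All initial conditions are run with the same Poisson clocks, coins and maps, which we call the \emph{marks}. This defines an order preserving random flow $\Phi_{s,t}$ and a filtration $\mc F_t$. Write $\sigma_t=\Phi_{0,t}(\sigma)$ and $\sigma^\pm_t=\Phi_{0,t}(\pm)$.

\subsection*{Examples}
Up to a linear change of time, \eqref{gen} includes the following models.

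(a) Glauber + Kawasaki dynamics, with heat bath flips for the Ising model at inverse temperature $\beta$ and exchanges at rate $\nu$ per bond. A heat bath update compares the sum of the neighbors with a random threshold, and is a zero temperature update with probability $\tanh2\beta$. Thus $\eps=(1-\tanh2\beta+2\nu)/\tanh2\beta$. The exchanges may also be biased in a fixed direction.

(b) The isotropic majority vote model \cite{O}, in which the outcome of each zero temperature update is reversed with probability $q$. Here $\pi$ resets a spin to a fair coin, and $\eps=2q/(1-2q)$. The variant in which a tie leaves the spin unchanged is not covered.

\subsection*{Steady states}
By monotonicity, the laws of $\sigma^\pm_t$ converge to invariant measures $\mu^\pm$. Let $m_*=E_{\mu^+}[\sigma(0)]=-E_{\mu^-}[\sigma(0)]$.

\begin{theorem}\label{mt1}
There exist $\eps_0>0$ and $C<\infty$, depending only on $R$, such that $m_*\ge1/2$ for all $\eps\le\eps_0$. In particular, $\mu^+\ne\mu^-$. Moreover, $m_*\to1$ as $\eps\to0$, and
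\[
0\le\E[\sigma^+_t(0)]-m_*\le Ce^{-(\log t)^2},\qquad t\ge1 .
\]
\end{theorem}

\subsection*{Interface fluctuations}
Fix $\theta_0\in[1/2,1)$ and a slope $|\theta|\le\theta_0$. To a site $z=(z_1,z_2)$ we assign the \emph{column} $x=z_1-z_2$ and the \emph{height} $y=z_1+z_2-\theta x$. The lattice axes correspond to $\theta=\pm1$. For $f\colon\Z\to\R$, let $\chi_f$ be the configuration which is $+1$ exactly on $\{y<f(x)\}$. The upper and lower boundaries of the interface of a trajectory $\sigma_t$ are
\begin{align*}
H^+_t(x)&=\sup\{y:\sigma_t(x,y)\ne\sigma^-_t(x,y)\},\\
H^-_t(x)&=\inf\{y:\sigma_t(x,y)\ne\sigma^+_t(x,y)\}.
\end{align*}
The trajectory coincides with $\sigma^-_t$ above $H^+_t$, and with $\sigma^+_t$ below $H^-_t$. Both boundaries are increasing functions of the initial configuration.

Let $Z_0\colon\R\to\R$ be bounded and Lipschitz, and start from $\chi_f$ with $f(x)=\sqrt N Z_0(x/N)$. Set $Z^{N,\pm}_t(u)=N^{-1/2}H^\pm_{N^2t}(Nu)$, interpolated linearly between integer times and columns.

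\begin{theorem}\label{mt2}
There exists $\eps_0=\eps_0(R,\theta_0)>0$ with the following property. For $\eps\le\eps_0$ and $|\theta|\le\theta_0$ there are constants $a,b>0$, independent of $Z_0$, such that $Z^{N,\pm}$ converge in law, locally uniformly, to the solution of
\[
\partial_tZ=a\,\partial^2_uZ+\sqrt b\,\dot W
\]
with initial condition $Z_0$. Here $\dot W$ is a space-time white noise. On each compact set of $(t,u)$, the width $|H^+-H^-|$ is at most $N^{1/9}$ with probability tending to one. As $\eps\to0$, $a\to1/2$ and $b\to1-\theta^2$.
\end{theorem}

\subsection*{Droplets}
The last result is the upper bound predicted by motion by curvature.

\begin{theorem}\label{mt3}
There exist $\eps_0>0$ and $C<\infty$, depending only on $R$, such that the following holds for $\eps\le\eps_0$. If $\sigma=-1$ outside $\{|z_1|+|z_2|\le n\}$, then $\sigma_t=\sigma^-_t$ for all $t\ge Cn^2$, with probability at least $1-Ce^{-(\log n)^2}$. The same holds with the signs reversed.
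\end{theorem}

\section{The induction on scales}\label{sec3}

Let $A=10^4$, $\ka_1=10^{-2}$ and $\ka_{i+1}=\ka_i^3$ for $1\le i\le10$. The point of this choice is that each exponent is much smaller than the square of the previous one. Set
\[
\alpha=\tfrac12+\ka_5,\quad\gamma=\tfrac12+\ka_9,\quad\La_\ell=\ell^{1+\ka_{10}},\quad q_\ell=e^{-(\log\ell)^2},\quad\omega_\ell=e^{-\sqrt{\log\ell}} .
\]
Denote by $[f]$ the $\alpha$-H\"older constant of $f\colon\Z\to\R$, and let $\mc H_\ell=\{f:[f]\le\omega_\ell\}$. Note that $\omega_\ell$ is larger than any negative power of $\ell$, and that $\omega_r/\omega_\ell\to\infty$ if $r\le\ell^{1-\ka_{11}}$.

Let $\Delta$ be the Laplacian of $\Z$, and $P^a_t=e^{at\Delta}$, with kernel $p^a_t$. Let $Q^a_t(x)=\int_0^tp^a_{2s}(x)\,ds$, so that $\sum_xQ^a_t(x)=t$. We use the standard tail bounds for $p_t$, together with
\[
|\nabla^kp_t|\le C(1+t)^{-(k+1)/2}\quad(k\ge0),\qquad|\nabla^kP_tf|\le C[f]\,t^{(\alpha-k)/2}\quad(k\ge1).
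\]
From now on observation times are integers, scales are square roots of integers, and integer parts are omitted. Constants depend only on $R$ and $\theta_0$.

We need four definitions.
\begin{itemize}
\item For the trajectory started from $\chi_f$, let $h_t(x)=h^f_t(x)$ be the point of $[f(x)-t,f(x)+t]$ closest to $H^+_t(x)$. The truncation only serves to make events of very small probability negligible in expectations.
\item A pair of functions $(f,g)$ is a \emph{bracket} at time $t$ if $f\le H^\pm_t\le g$. Its \emph{gap} is $g-f$.
\item A trajectory is \emph{$\ell$-sharp} at $x$ if all the numbers $H^\pm(x')$ with $|x'-x|\le\ell^{1-3\ka_5/2}$ lie in one interval of length $\ell^{1/2-2\ka_8}$.
\item Two trajectories \emph{agree} at $x$ if they have the same $H^\pm(x)$ and the same spins between these heights. When they use the same marks, this means that they coincide in the whole column.
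\end{itemize}

The \emph{estimates at scale $\ell$}, with constants $a=a_\ell$ and $b=b_\ell$, are the following seven statements. In them $f,f',g\in\mc H_\ell$ and $t\le\ell^2$ are arbitrary.

\smallskip\noindent{\bf (B)} \emph{Bulk.} $\P[\Phi_{0,2\ell}(\pm)(0)\ne\Phi_{\ell,2\ell}(\pm)(0)]\le q_\ell^{A^3}$.

\smallskip\noindent{\bf (C)} \emph{Concentration.} Starting from $\chi_f$, $\P[\,|H^\pm_t(0)-P^a_tf(0)|>\ell^\gamma]\le q_\ell^{A^2}$.

\smallskip\noindent{\bf (H)} \emph{Healing.} Let $f\le g$ and $\chi_f\le\sigma\le\chi_g$. Suppose that $g-f\le\ell^{1/2-\ka_8}$ on $[-\ell,\ell]$, and $g-f\le\ell^{1/2+\ka_6}$ on $[-\ell\log\ell,\ell\log\ell]$. Then, with probability at least $1-q_\ell^A$, the trajectory is $\ell$-sharp on $[-3\ell,3\ell]$ at time $\ell^2$.

\smallskip\noindent{\bf (L)} \emph{Locality.} Let $\chi_f\le\sigma\le\chi_{f+\ell^{1/9}}$ and $\chi_{f'}\le\sigma'\le\chi_{f'+\ell^{1/9}}$, with $\sigma=\sigma'$ in the strip $|x|\le\La_\ell$. Run $\sigma'$ with the marks of $\sigma$, resampled in some deterministic region outside the strip. With probability at least $1-q_\ell$, the trajectories agree at $0$ at all times up to $\ell^2$.

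\smallskip\noindent{\bf (M)} \emph{Merging.} Let $f\le g$ and $[f],[g]\le\omega_\ell/2$. Suppose that $g-f\le\mu\sqrt\ell$ on $[-3\La_\ell,3\La_\ell]$, where $\mu\ge\ell^{-\ka_3}$. With probability at least $1-\mu\ell^{2\ka_9}$, the trajectories from $\chi_f$ and $\chi_g$ agree on $[-\ell,\ell]$ at time $\ell^2$.

\smallskip\noindent{\bf (D)} \emph{Drift.} The error $\mf e_t(f):=\E h^f_t-P^a_tf$ satisfies $|\mf e_t(f)|\le\ell^{1/2-2\ka_1}$.

\smallskip\noindent{\bf (V)} \emph{Covariance.} The error
\[
\mf v_t(f)(x,x'):=\Cov(h^f_t(x),h^f_t(x'))-b\,Q^a_t(x-x')
\]
satisfies $|\mf v_t(f)|\le\ell^{1-\ka_1}$.

\begin{theorem}\label{ind}
For every large $\ell_0$ there is $\eps_0>0$ such that the estimates hold at all scales $\ell\ge\ell_0$, for all $\eps\le\eps_0$, all balanced $\pi$ and all $|\theta|\le\theta_0$. Here $a_\ell\in[1/4,1]$ and $b_\ell\in[(1-\theta^2)/2,2]$.
\end{theorem}

By Proposition \ref{base}, the estimates hold for $\eps=0$ at all large scales, with $a=1/2$, $b=1-\theta^2$ and room to spare. By the finite speed of propagation, recalled below, each of them depends only on a bounded space-time region, up to an arbitrarily small error. If $\eps$ is small, this region is unlikely to contain a mark of the perturbation. We choose $\eps_0$ so that the estimates hold for $\ell_0\le\ell\le\ell_0^{100}$, and so that $\P[\sigma^+_{\ell_0}(0)=-1]\le1/8$.

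Until the end of Section \ref{sec7}, we fix $\ell>\ell_0^{100}$ and assume the estimates at all scales in $[\ell_0,\ell)$. We prove them at scale $\ell$ in the order in which they are listed.

\subsection*{Conventions}
Counting chains of overlapping marks gives a constant $v$ with the following property. Except with probability $e^{-s}$, no information reaches a given site from distance greater than $vs$ within time $s$. We may therefore work in a space-time window of polynomial size, which shrinks at a bounded speed. The words ``everywhere'' and ``all times'', and all brackets, refer to this window. Outside it we modify configurations freely and extend brackets by constants. The results of this section hold for windows of size up to $\ell^{20}$, and size $\ell^4$ suffices in Sections \ref{sec4} to \ref{sec7}.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $q_\ell^c$ for some $c>0$. Union bounds over the window are then harmless. By Markov's inequality, w.o.p. the conditional probability of such an event given $\mc F_t$ is also overwhelming.

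\subsection*{Restarting a trajectory}
Let $w=\ell^{1/25}$. The \emph{cleaned} configuration $\bar\sigma_s$ is obtained from $\sigma_s$ as follows. In column $x$, consider the numbers $H^\pm_s(x')$ with $|x'-x|\le2vw$. Set to $-1$ the spins more than $2vw$ above all of them, and to $+1$ those more than $2vw$ below all of them. If $(f,g)$ is a bracket with $[f],[g]\le1$, then
\[
\chi_{f-\ell^{1/20}}\le\bar\sigma_s\le\chi_{g+\ell^{1/20}} .
\]

\begin{lemma}\label{restart}
There is an event $\mc B$, with $\P[\mc B^c]\le q_\ell^{10A^2}$, on which the following holds everywhere and for every trajectory. Information travels at most $vw$ in time $w$, and $H^-\le H^++\ell^{1/20}$. For $0\le s\le t-w$,
\[
\Phi_{s,t}(\pm)=\sigma^\pm_t,\qquad\Phi_{s,t}(\bar\sigma_s)=\sigma_t .
\]
\end{lemma}

\begin{proof}
Let $\mc B$ be the event that three properties hold for all $s$. The first is the speed bound. The second is $\Phi_{s-w,s+w}(\pm)=\Phi_{s,s+w}(\pm)$. The third is that every vertical segment of length $\ell^{1/20}$ contains a site where $\Phi_{s-w,s}(+)\ne\Phi_{s-w,s}(-)$.

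By (B), the second property fails at a given point with probability at most $2q_w^{A^3}\le q_\ell^{15A^2}$. For the third, (B) at the scales $2^k\ell_0\le w$ gives
\begin{equation}\label{dyadic}
\P[\sigma^+_w(0)=-1]\le\P[\sigma^+_{\ell_0}(0)=-1]+\sum_{k\ge0}q_{2^k\ell_0}^{A^3}\le\tfrac14 .
\end{equation}
So each site has the required property with probability at least $1/2$. A segment contains $c\ell^{1/100}$ sites which, under the speed bound, depend on disjoint sets of marks. This bounds $\P[\mc B^c]$.

Iteration of the second property, and monotonicity, give $\Phi_{s,t}(\pm)=\sigma^\pm_t$. The third gives $H^-\le H^++\ell^{1/20}$, because $\sigma^+=\sigma^-$ at heights $H^+<y<H^-$.

Consider a site whose $vw$-neighborhood contains a spin set to $-1$ by the cleaning. The whole neighborhood lies above $H^+_s$, so that $-\le\bar\sigma_s\le\sigma_s=\sigma^-_s$ there. The two extremes give the same spin at time $s+w$, and hence so does $\bar\sigma_s$. Spins set to $+1$ are treated in the same way, and the other sites are not affected.
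\end{proof}

To \emph{restart} at a stopping time $s$ means to apply an estimate, conditionally on $\mc F_s$, to the trajectory from $\bar\sigma_s$ or to the trajectories which enclose it. On $\mc B$ the conclusion transfers to the original trajectory. During the first $w$ units of time, a H\"older bracket deteriorates only by $O(\ell^{1/20})$. A sequence of restarts is abandoned as soon as $\mc B$ is seen to fail, so that $\P[\mc B^c]$ is counted only once.

For example, let $(f,g)$ be a bracket at time $s$, with $f,g\in\mc H_r$ and $r\ge\ell^{1/7}$. Unless $\mc B$ fails or (C) at scale $r$ fails somewhere,
\begin{equation}\label{move}
(P_tf-2r^\gamma,\ P_tg+2r^\gamma)\ \text{ is a bracket at time $s+t$, for all } t\le r^2 .
\end{equation}

\begin{lemma}\label{loc}
Let $\sqrt\ell\le r<\ell$ and $f\in\mc H_r$. W.o.p., $h^f_{r^2}(x)$ is unchanged when the marks outside
\[
\mc O_x=\{(x',y):|x'-x|\le\La_r,\ |y-f(x')|\le r^\alpha\}
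\]
are resampled. Thus it equals w.o.p. a function of the marks in $\mc O_x$.
\end{lemma}

\begin{proof}
First resample outside the tube $|y-f|\le r^\alpha$. By (C), both interfaces stay within $r^\alpha/4$ of $f$. Assume $\mc B$ for both sets of marks. By induction over time steps of length $w$, the trajectories coincide on $|y-f|\le3r^\alpha/4$. Indeed, within $r^\alpha/2$ of $f$ this follows from the speed bound. Further out, both equal $\Phi_{t-w,t}(\pm)$, which depends only on common marks. Now resample outside the strip $|x'-x|\le\La_r$ and apply (L).
\end{proof}

\subsection*{The width of the interface}

\begin{lemma}\label{tight}
Let $(f,g)$ be a bracket with $[f],[g]\le\omega$. There is a bracket $f\le f'\le g'\le g$ with $[f'],[g']\le\omega'=\omega+r^{-\ka_5/5}$ and the following property. Its gap is at most $r^{1/2-2\ka_8}$ at every $x$ where the trajectory is $r$-sharp and $g(x)-f(x)\le r^{1/2+2\ka_6}$.
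\end{lemma}

\begin{proof}
Let $g'(x)=\sup_{x',\pm}\{H^\pm(x')-\omega'|x-x'|^\alpha\}$, and define $f'$ symmetrically. If $|x-x'|>r^{1-3\ka_5/2}$, then $r^{-\ka_5/5}|x-x'|^\alpha\ge r^{1/2+2\ka_6}$. So, for $x$ as in the statement, the term indexed by $x'$ is at most $f(x)$. Hence $g'(x)$, and likewise $f'(x)$, lies in the interval given by sharpness.
\end{proof}

The next result is available at once for the scales in $[\sqrt\ell,\ell)$, and at scale $\ell$ after Section \ref{sec5}.

\begin{proposition}\label{thin}
Assume {\rm(B)}, {\rm(C)} and {\rm(H)} up to scale $\ell$. Let $f\in\mc H_\ell$, $t\le\ell^2$ and $\chi_f\le\sigma\le\chi_{f+t^{1/5}}$. With probability at least $1-q_\ell^{100}$, there is a bracket at time $t$ with gap at most $\ell^{1/10}$ and H\"older constants at most $[f]+\ell^{-\ka_5/40}$.
\end{proposition}

\begin{proof}
For $t\le\ell^{1/3}$, apply (C) at scale $\ell^{1/6}$. Otherwise write $t=\rho_1^2+\dots+\rho_k^2$, where $\rho_1\sim\sqrt t$, $\rho_{i+1}\sim\rho_i^{1-\ka_8}$ and $\ell^{1/7}\le\rho_k\le\ell^{1/5}$. The number $k$ is bounded.

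Suppose that the $i$-th period starts with gap at most $\rho_i^{1/2-\ka_8}$ everywhere. By (H) at scale $\rho_i$, \eqref{move} and Lemma \ref{tight}, it ends with gap at most $\rho_i^{1/2-2\ka_8}$. After a restart, the gap is at most $\rho_{i+1}^{1/2-\ka_8}$. The H\"older constants grow by $\sum_i\rho_i^{-\ka_5/5}$, and so remain admissible at each scale. The probability of a failure is at most a power of $\ell$ times $q_\ell^{A/49}$.
\end{proof}

For the trajectory from $\chi_f$, let $\hat h_t$ be the lower function of this bracket, and let $\hat h_t=f$ on the exceptional event. W.o.p., $|h_t-\hat h_t|\le\ell^{1/10}$. Indeed, by (C) the truncation is inactive for $t>\ell^{1/3}$, and it always moves $H^+_t$ towards $P_tf$.

Suppose that $D\ge0$ is within $C\ell^{1/10}$ of a function with H\"older constant at most one. For $\ka_3\le\delta\le\ka_1$ and $r\ge\ell^{1-\ka_4}$,
\begin{equation}\label{sup}
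\sum_{|x'-x|\le r}D(x')\le\ell^{3/2-\delta}\quad\Longrightarrow\quad D(x)\le\ell^{1/2-\delta/4}.
\end{equation}
This holds because a value $D(x)\ge d\gg\ell^{1/10}$ forces $D\ge d/2$ on $cd^{1/\alpha}$ columns.

\begin{lemma}\label{step}
Assume Proposition \ref{thin} at scale $\ell$. Let $f\in\mc H_\ell$, $\ell^{1-\ka_2}\le r\le\ell^{1-\ka_{11}}$, $s\le r^2$ and $t+s\le\ell^2$. With the constants of scale $r$,
\begin{equation}\label{dec}
h_{t+s}=P_sh_t+\mf e_s(\hat h_t)+\xi+\zeta .
\end{equation}
Here $\xi$ is the height at time $t+s$ of the trajectory started at time $t$ from $\chi_{\hat h_t}$, centered given $\mc F_t$. W.o.p., $|\xi|\le3r^\gamma$ and $\E[\zeta(x)^2|\mc F_t]\le C\ell^{2/3}$.
\end{lemma}

\begin{proof}
Let $g\in\mc H_r$, and let $0\le d\le C\ell^{1/9}$ be an even integer. Vertical shifts by even integers are lattice translations. So $h^{g+d}_s(x)-h^{g-d}_s(x)$ is nonnegative with mean $2d$. By (C) it is at most $3r^\gamma$ w.o.p. Therefore
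\begin{equation}\label{L2}
\E\big[(h^{g+d}_s(x)-h^{g-d}_s(x))^2\big]\le C\ell^{1/9+\gamma}\le\ell^{2/3}.
\end{equation}
Restart at time $t$, with $g=\hat h_t$ and $d\sim\ell^{1/9}$. W.o.p., both $h_{t+s}$ and the height started from $\chi_g$ lie between these two heights, up to $O(\ell^{1/10})$. This bounds $\zeta$. The bound on $\xi$ is (C).
\end{proof}

\section{Bulk and concentration estimates}\label{sec4}

\begin{proposition}\label{pB}
Estimate {\rm(B)} holds at scale $\ell$.
\end{proposition}

The proof rests on an erosion lemma. Take $\theta=0$, and call a translate of $[-\rho,\rho]\times[-\rho^{1/2+\ka_6},\rho^{1/2+\ka_6}]$ a \emph{$\rho$-box}.

\begin{lemma}\label{erode}
For each fixed $k$ there is $C_k$ such that the following holds for large $\ell$. Let $\ell^{1/4}\le\rho\le\ell^{1/3}$, and let $\sigma=-1$ outside $k$ $\rho$-boxes. With probability at least $1-q_\ell^{A^2/20}$, the set $\{\sigma_t\ne\sigma^-_t\}$ stays in $k$ fixed $C_k\rho$-boxes and is empty at time $C_k\rho^2$.
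\end{lemma}

\begin{proof}
Consider one box, centered at the origin. Then $\sigma\le\chi_f$ for
\[
f(x)=\rho^{1/2+\ka_6}\max\{-1,\min\{2,3-|x|/\rho\}\},\qquad[f]\le3\rho^{\ka_6-\ka_5}.
\]
For a large constant $C'$, we have $P_tf(x)\le-\rho^{1/2+\ka_6}/2$ if $|x|\ge C'\rho$ or $t=(C'\rho)^2$. By (C) at scale $C'\rho$, the set $\{\sigma_t\ne\sigma^-_t\}$ lies below $P_tf+(C'\rho)^\gamma$. The dynamics reflected by $z\mapsto-z$ is also balanced, so the symmetric bound holds from below. Since $\ka_9\ll\ka_6$, the two bounds prove the lemma for $k=1$.

For several boxes, whenever the concentric $2C_1\rho$-boxes of two of them meet, cover these two by one box and multiply $\rho$ by a constant. This stops after fewer than $k$ steps. The discrepancies produced by the resulting boxes then stay far apart. No mark involves two of them, so they evolve as they would separately.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pB}]
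By symmetry we treat the sign $-$. Consider only times $s$ which are multiples of $w$. Call $(s,z)$ a \emph{fault} if $\Phi_{s-2w,s}(-)(z)\ne\Phi_{s-w,s}(-)(z)$. Under the speed bound a fault depends on the marks within distance $Cw$, and its probability is at most $q_w^{A^3}$. Hence, except with probability $q_\ell^{2A^3}$, there are no $2000$ faults depending on disjoint sets of marks. All faults are then covered by $2000$ space-time cubes of side $Cw$.

Let $E_s=\{\sigma^-_s\ne\Phi_{s-w,s}(-)\}$, so that $E_w=\emptyset$. The set $E_{s+w}$ is contained in the union of the $vw$-neighborhood of $E_s$ and the faults at time $s+w$. Suppose that $E_s$ is covered by $k$ $\rho$-boxes. Let $\sigma$ be $+1$ exactly on the concentric $2\rho$-boxes. Until the next fault,
\[
\Phi_{t-w,t}(-)=\Phi_{s,t}(-)\le\sigma^-_t\le\Phi_{s,t}(\sigma),\qquad t\ge s+w .
\]
It is enough to check the last inequality at $t=s+w$. Within $vw$ of $E_s$ its right side is $\Phi_{s,t}(+)$, and elsewhere its left side is $\Phi_{s,t}(-)$.

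When $E_s$ becomes nonempty, cover it with $\ell^{1/4}$-boxes and apply Lemma \ref{erode} to $\sigma$. Start again at the first time when a fault occurs or the conclusion of the lemma is violated. At that time $E$ is covered by boundedly many boxes, and $\rho$ has grown by a bounded factor. There are boundedly many times with faults. Each application of the lemma fails with conditional probability at most $q_\ell^{A^2/20}$. So there are at most $40A$ failures, except with probability $Cq_\ell^{2A^3}$.

On this event $k$ and $\rho/\ell^{1/4}$ stay bounded, and $E_s$ is nonempty for a total time $O(\sqrt\ell)$. Choose $s\in[\ell+w,2\ell]$ with $E_s=\emptyset$. Then $\sigma^-_s=\Phi_{s-w,s}(-)\le\Phi_{\ell,s}(-)\le\sigma^-_s$ everywhere, which proves (B).
\end{proof}

\begin{proposition}\label{pC}
Let $r=\ell^{1-\ka_7}$. Estimate {\rm(C)} holds at scale $\ell$ with $a=a_r$, and with $\ell^\gamma/2$ in place of $\ell^\gamma$.
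\end{proposition}

We use (C) in this form until $a_\ell$ is defined in Section \ref{sec7}.

\begin{proof}
We bound $H^\pm$ from above; the lower bound is the same. Let $M=\ell/r$, $P=P_{r^2}$ and $f_0=f$. Given $f_j$, start from $\chi_{f_j}$ at time $jr^2$ and run for time $r^2$. Let $f_{j+1}$ be the upper function given by Proposition \ref{thin} at scale $r$, raised by $\ell^{1/10}$. By Lemma \ref{restart}, each of these trajectories dominates the previous ones from time $w$ after its start. For $j\le M^2$ we have $[f_j]\le\omega_\ell+M^2r^{-\ka_5/40}\le\omega_r$.

By (D), (C) and Lemma \ref{loc}, w.o.p.
\[
f_{j+1}=Pf_j+\xi_j+O(r^{1/2-2\ka_1}).
\]
Given the past, the variables $\xi_j(x)$ are centered, bounded by $Cr^\gamma$, and have dependence range $2\La_r$. Split $\Z$ into blocks of this length, and apply Hoeffding's lemma to the odd and even blocks separately. It shows that $P^k\xi_j(x)$ is conditionally sub-Gaussian with variance factor $Cr^{2\gamma+\ka_{10}}(1+k)^{-1/2}$. These factors sum to at most $CMr^{2\gamma+\ka_{10}}$. Hence, w.o.p.,
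\[
|f_j-P^jf|\le M^{1/2}r^{\gamma+\ka_{10}}\le\ell^{\gamma-\ka_7\ka_9+\ka_{10}} .
\]
Use (C) at scale $r$ for the intermediate times. We obtain that w.o.p., everywhere and for all $t\le\ell^2$,
\begin{equation}\label{weakC}
H^\pm_t\le P_tf+\ell^\gamma/\log^2\ell .
\end{equation}

It remains to improve the probability. At the first time $s$ when \eqref{weakC} fails, restart from the function $P_sf+2\ell^\gamma/\log^2\ell$, which belongs to $\mc H_\ell$. Apply \eqref{weakC} to it, and repeat. On $\mc B$, the bound $P_tf+\ell^\gamma/2$ can be exceeded only after $\log\ell$ successive failures. These have probability at most $q_\ell^{c\log\ell}$.
\end{proof}

\section{A healing estimate}\label{sec5}

\begin{proposition}\label{pH}
Estimate {\rm(H)} holds at scale $\ell$.
\end{proposition}

Let $r=\ell^{1-\ka_7}$ and $M=\ell/r$. The initial gap is too large for (H) at scale $r$. We first create a very thin interval by merging. This interval acts as an absorbing set for the gap, and keeps the gap near its endpoints small enough for it to spread.

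We shall construct at most $CM^2$ brackets. Each is obtained from an earlier one by \eqref{move}, possibly tightened by Lemma \ref{tight} or Proposition \ref{thin}. We disregard the event, of probability at most $q_\ell^{2A}$, that $\mc B$ or one of the uses of \eqref{move} fails. Each tightening adds at most $\ell^{-\ka_5/50}$ to the H\"older constants, which therefore stay below $2\omega_\ell$. Each use of \eqref{move} applies a heat kernel to the gap and adds at most $4\ell^\gamma$. Since $M^2\ell^\gamma\ll\ell^{1/2+\ka_6}$, every gap $W$ satisfies
\begin{equation}\label{apriori}
W\le2\ell^{1/2+\ka_6}\quad\text{on }[-10\ell,10\ell].
\end{equation}

\begin{lemma}\label{attempt}
Suppose that at time $s$ the gap is at most $G$ on $[-\ell/2,\ell/2]$, where $\ell^{1/2-3\ka_8}\le G\le\ell^{1/2-\ka_8/2}$. Let $\rho=G^2\ell^{6\ka_9}$. With conditional probability at least $1-q_\ell^{1/2}$, at all times $s+\rho^2+jr^2$ in $[s+2\rho^2,\ell^2]$ there is a bracket with gap at most $\sqrt r$ on $[-4\ell,4\ell]$.
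\end{lemma}

\begin{proof}
Restart at time $s$, and run the two enclosing trajectories for time $\rho^2$. In $[-\ell/4,\ell/4]$ choose $\ell^{\ka_8/3}$ intervals of length $2\rho$ at mutual distance at least $3\La_\rho$. By (M) at scale $\rho$, with $\mu=2\ell^{-3\ka_9}$, the two trajectories agree on any given interval with probability at least $1/2$. By (L) at scale $\rho$, these events coincide with independent events, except with probability $q_\ell^{2/3}$. Hence, with the required probability, they agree on one of the intervals, say $I_0$. Apply Proposition \ref{thin} at scale $\rho$ to both trajectories. We obtain a bracket whose gap $W_0$ is at most $3\ell^{1/10}$ on $I_0$, and at most $\sqrt\ell$ on $[-2\ell/5,2\ell/5]$.

Let $u=rM^{-3/4}$, and let $I_j$ be the $ju$-neighborhood of $I_0$ in $[-4\ell,4\ell]$. With $P=P_{r^2}$, we construct brackets at the times $s+\rho^2+jr^2$ whose gaps satisfy
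\begin{equation}\label{wave}
W_j\le r^{1/2-2\ka_8}\ \text{ on }I_j,\qquad W_j\le PW_{j-1}+4r^\gamma\ \text{ everywhere}.
\end{equation}
Suppose that this has been done up to step $j$. We claim that
\begin{equation}\label{near}
W_j(x)=o(r^{1/2+\ka_6})\quad\text{if }\operatorname{dist}(x,I_j)\le r\log r .
\end{equation}
Let $Y$ be the random walk with transition kernel $P$, started at $x$, and let $n=\min\{j,M^{8/5}\}$. Iterating \eqref{wave},
\[
W_j(x)\le CM^2r^\gamma+E\big[\,W_{j-n}(Y_n)\,;\ Y_i\notin I_{j-i}\text{ for all }i\le n\,\big].
\]
The first term is $o(r^{1/2+\ka_6})$. Up to a negligible event, the walk moves by $o(\ell)$ and does not jump over $I_0$.

If $n=j$, then $ju=o(\ell)$. So $|Y_n|\le2\ell/5$, and the expectation is at most $C\sqrt\ell$.

If $n<j$, the distance from $Y_i$ to $I_{j-i}$ is dominated by a random walk with step variance of order $r^2$ and drift $u$, started below $r\log r$. Since $n\gg M^{3/2}\log^2\ell$, this walk leaves $(0,r^2/u)$ within $n$ steps, up to a negligible event. By the gambler's ruin estimate, it leaves through the upper end with probability at most $CM^{-3/4}\log\ell$. By \eqref{apriori}, the expectation is at most $C\ell^{1/2+\ka_6}M^{-3/4}\log\ell$. This proves \eqref{near}.

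We may thus restart and apply (H) at scale $r$ to every subinterval of $I_j$ of length $2r$. At the next step the trajectory is $r$-sharp on the $2r$-neighborhood of $I_j$, which contains $I_{j+1}$. Now \eqref{move}, \eqref{apriori} and Lemma \ref{tight} give \eqref{wave} for $j+1$. Finally, $I_j=[-4\ell,4\ell]$ once $j\ge5M^{7/4}$, and $5M^{7/4}r^2\le\rho^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pH}]
Call the construction in Lemma \ref{attempt} an \emph{attempt}. The first starts at time $0$, with $G=\ell^{1/2-\ka_8}$. When an attempt fails we start another one, with a bracket chosen as follows.

Suppose that the attempt began with gap at most $G$ on an interval $J$. During its first $3\rho^2$ units of time, \eqref{move} at scale $2\rho$ gives a gap at most $G\ell^{5\ka_9}$ on $J$ shortened by $o(\ell)$. At any later time, up to and including its failure, apply \eqref{move} at scale $r$ to the last successful step. This gives a gap at most $Cr^\gamma\le\ell^{1/2-3\ka_8}$ on $[-4\ell,4\ell]$ shortened by $o(\ell)$. The next attempt uses $G\ell^{5\ka_9}$ or $\ell^{1/2-3\ka_8}$, respectively, in place of $G$.

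Since $A\ka_9\ll\ka_8$, the hypotheses of Lemma \ref{attempt} hold for the first $3A$ attempts. The probability that all of them fail is at most $q_\ell^{3A/2}$. Otherwise, by time $o(\ell^2)$ some attempt has lasted longer than its initial period $3\rho^2$. From then on, by the previous paragraph, there is always a bracket with gap at most $\ell^{1/2-5\ka_8/2}$ on $[-7\ell/2,7\ell/2]$.

Apply \eqref{move} once more, from time $\ell^2-r^2$. The resulting bracket has gap $O(\ell^{1/2-5\ka_8/2})$ on $[-13\ell/4,13\ell/4]$, and gradients at most $Cr^{\alpha-1}$. As $\ell^{1-3\ka_5/2}r^{\alpha-1}\le\ell^{1/2-\ka_5/3}$, the trajectory is $\ell$-sharp on $[-3\ell,3\ell]$.
\end{proof}

\section{Locality and merging}\label{sec6}

\begin{proposition}\label{pL}
Estimate {\rm(L)} holds at scale $\ell$.
\end{proposition}

\begin{proof}
Let $r=\ell^{1-\ka_{11}}$ and $M=\ell/r$. Except with probability $q_\ell^{90}$, the event $\mc B$ holds for both sets of marks, and the conclusion of Proposition \ref{thin} holds for both trajectories at all times in $[\ell^{2/3},\ell^2]$. Up to time $\ell^{2/3}$, the trajectories agree on $|x|\le\La_\ell/2$ by the speed bound. We then proceed in steps of duration at most $r^2$.

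Suppose that a step begins with agreement on $|x|\le X$, where $\La_\ell/4\le X\le\La_\ell/2$. The cleaned configurations coincide on $|x|\le X-\ell^{1/20}$, and they are thin enough for (L) at scale $r$. So w.o.p. the agreement persists on $|x|\le X-2\La_r$ for time $r^2$. If it does not, we end the step at the first violation. In either case, by the speed bound, agreement holds on $|x|\le X-3\La_r$ throughout the step.

Call the step \emph{normal} if it lasts $r^2$ and ends with agreement on $|x|\le X-r\log^2\ell$. We claim that this has conditional probability at least $1-\ell^{-\ka_3/2}$. It is enough to consider the columns
\[
J=\{x:\ X-2\La_r\le|x|\le X-r\log^2\ell\}.
\]
For these, by (L) at scale $r$, we may run both configurations with the same marks. Take the minimum and the maximum of the two brackets. Both configurations then lie between $\chi_f$ and $\chi_g$, where $[f],[g]\le2\omega_\ell$ and $g-f\le3\ell^{1/10}$ on $|x|\le X$.

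Let $\rho=r^{1-2\ka_{10}}$, so that $3\La_\rho\le r$. Let $D=h^g-h^f\ge0$, evaluated at time $r^2-\rho^2$. By (D) at scale $r$, $\E D(x)\le3r^{1/2-2\ka_1}$ within distance $2r$ of $J$. By Markov's inequality, the sum of $D$ over these columns is at most $\ell^{3/2-\ka_1}$, with probability at least $1-\ell^{-\ka_1/2}$. Then $D\le\ell^{1/2-\ka_1/4}$ within distance $r$ of $J$, by \eqref{sup}. Restart, and apply (M) at scale $\rho$, with $\mu=\rho^{-\ka_3}$, to $C\La_r/\rho$ intervals covering $J$. This proves the claim.

The probability that $\log^2\ell$ of the first $2M^2$ steps are not normal is at most $(2M^2\ell^{-\ka_3/2})^{\log^2\ell}\le q_\ell^2$. Otherwise time $\ell^2$ is reached within these steps, and $X$ decreases in total by at most
\[
C(M^2r+\La_r)\log^2\ell=o(\La_\ell).\qedhere
\]
\end{proof}

\begin{proposition}\label{pM}
Estimate {\rm(M)} holds at scale $\ell$.
\end{proposition}

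\begin{proof}
We may assume $\mu\le1$. Write $\La=\La_\ell$. By (L), we may multiply $g-f$ by a piecewise linear cutoff which equals one on $[-2\La,2\La]$ and vanishes outside $[-3\La,3\La]$. The new function $g$ belongs to $\mc H_\ell$. Let
\[
D_t=h^g_t-h^f_t\ge0,\qquad m_t=\sum_{|x|\le5\La}D_t(x),\qquad\underline m=\ell^{3/2-20\ka_3}.
\]
By (L) and (C), w.o.p. the trajectories agree outside $[-4\La,4\La]$ and $D_t\le3\ell^\gamma$. We first show that the area $m_t$ falls below $\underline m$.

Let $\rho=\ell^{1-\ka_2}$. Apply Lemma \ref{step} at scale $\rho$ to both trajectories, and sum over $x$. The heat kernel preserves the sum of $D_t$, up to a negligible error. So
\begin{equation}\label{area}
m_{t+\rho^2}-m_t=X+X',\qquad X=\sum_{|x|\le5\La}(\xi^g(x)-\xi^f(x)),
\end{equation}
where the conditional $L^2$ norm of $X'$ is at most $\ell^{3/2-\ka_1}$. By \eqref{move}, the increment is w.o.p. at most $C\La\rho^\gamma=o(\underline m)$ in absolute value.

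Suppose that $m_t\ge\underline m$, and let $S=\{x:D_t(x)\ge m_t/(20\La)\}$. This set carries at least half of the area, so $|S|\ge cm_t\ell^{-\gamma}$. For $x\in S$ the two interfaces are at distance much larger than $\La_\rho^\alpha$. The region which Lemma \ref{loc} assigns to $\xi^g(x)$ is therefore disjoint from those of all the $\xi^f(x')$, and the corresponding covariances are negligible. Let $Y=\sum_{x\in S}\xi^g(x)$. We have $Q_{\rho^2}\ge0$, $\sum_xQ_{\rho^2}(x)=\rho^2$ and $\La\rho^{1-\ka_1}\ll\rho^2$. Hence (V) gives, conditionally on $\mc F_t$,
\[
\Cov(X,Y)\ge c|S|\rho^2,\qquad\Var Y\le C|S|\rho^2 .
\]
By Schwarz inequality, $\Var X\ge cm_t\rho^2\ell^{-\gamma}$.

Let $\phi(m)=m\log(\ell^2/m)$, so that $\phi''(m)=-1/m$. The term $X'$ is negligible in the Taylor expansion of $\phi$, because $\ka_2\ll\ka_1$. Thus, on $\{m_t\ge\underline m\}$, w.o.p.
\[
\E[\phi(m_{t+\rho^2})-\phi(m_t)\,|\,\mc F_t]\le-c\rho^2\ell^{-\gamma}.
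\]
Let $\tau$ be the first multiple of $\rho^2$ at which $m_t<\underline m$. Since $\phi\ge0$ on $[0,\ell^2]$ and $m_0\le7\mu\sqrt\ell\,\La$, optional stopping yields
\begin{equation}\label{tau}
\P[\tau>\ell^2/2]\le C\ell^{\gamma-2}\,\mu\sqrt\ell\,\La\log\ell=C\mu\ell^{\ka_9+\ka_{10}}\log\ell .
\end{equation}

Now let $r=\ell^{1-\ka_7}$, and consider the times $\tau$, $\tau+r^2$ and $\tau+2r^2$. By \eqref{area} with $r$ in place of $\rho$, the conditional mean of the area at these times is at most $2\underline m$. So the area is at most $\ell^{3/2-18\ka_3}$ at all three, except with probability $C\ell^{-2\ka_3}$. In that case $D\le\ell^{1/2-4\ka_3}$ by \eqref{sup}. At each of the three times restart, and apply (M) at scale $r$, with $\mu=r^{-\ka_3}$, to $C\La/r$ intervals. The trajectories then merge everywhere with conditional probability at least $1-\ell^{-\ka_3/2}$, and once merged they stay so. The three trials add $C\ell^{-3\ka_3/2}$ to the bound \eqref{tau}. The sum is less than $\mu\ell^{2\ka_9}$.
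\end{proof}

\section{Boltzmann-Gibbs principle}\label{sec7}

Throughout this section, $f\in\mc H_\ell$ and
\[
r=\ell^{1-\ka_4},\qquad M=\ell/r,\qquad m=M^{4/5},\qquad\La=\La_r .
\]
The objects $P,Q,\mf e,\mf v$ are those of scale $r$. Let $\tau_xg=g(x+\cdot)$ and $(\mathsf Sg)(x)=-g(-x)$.

Consider a function $F$ on $\{g:[g]\le3\omega_\ell\}$ with values in $[-1,1]$. We call it \emph{local} if $|F(g)-F(g')|\le\ell^{-1/10}$ whenever the oscillation of $g-g'$ on $[-4\La,4\La]$ is at most $\ell^{1/9}$. We call it \emph{odd} if $|F(\mathsf Sg)+F(g)|\le\ell^{-1/10}$ for all $g$.

\begin{theorem}[Boltzmann-Gibbs principle]\label{BG}
Let $F$ be local, and put $F_t(x)=\E F(\tau_x\hat h^f_{t+r^2})$ for $0\le t\le\ell^2-r^2$. There is $\bar F\in[-1,1]$, independent of $f,t,x$, such that
\begin{equation}\label{bg1}
F_t(x)=\bar F+O(\ell^{3\ka_5}m^{-1/2}),\qquad t\ge m^2r^2 .
\end{equation}
If $F$ is also odd, there is $\lambda$, independent of $f,t,x$, such that $|\lambda|\le r^{3/2}\ell^{\ka_5}$ and
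\begin{align}
F_t(x)&=\lambda\,\Delta P_tf(x)+O(\ell^{6\ka_5}m^{-2}),&&t\ge m^2r^2,\label{bg2}\\
|F_t(x)|&\le C\ell^{3\ka_5}(t/r^2)^{-3/4},&&t\ge r^2 .\label{bg3}
\end{align}
\end{theorem}

The proof compares $h$ with the solution of
\[
d\mc Z_t(x)=a_r\Delta\mc Z_t(x)\,dt+\sqrt{b_r}\,dB_t(x),\qquad\mc Z_0=f,
\]
where the $B(x)$ are independent Brownian motions. Thus $\mc Z_t=P_tf+\mc N_t$, where $\mc N_t$ is a centered Gaussian field with covariance $b_rQ_t$.

\begin{lemma}\label{clt}
Fix $n\le\ell^{10\ka_3}$ points $(t_i,x_i)$ with $t_i\le\ell^2$. Let $\Psi\colon\R^n\to[-1,1]$ have partial derivatives of order $k\le3$ bounded by $\ell^{-k/2+20k\ka_3}$. Then
\[
\big|\,\E\Psi\big((h_{t_i}(x_i))_i\big)-\E\Psi\big((\mc Z_{t_i}(x_i))_i\big)\big|\le\ell^{-\ka_2/3}.
\]
\end{lemma}

\begin{proof}
Let $\rho=\ell^{1-\ka_2}$. By \eqref{move}, rounding the $t_i$ down to multiples of $\rho^2$ changes the heights by $O(\rho^\alpha)$ w.o.p., and the same is true of $\mc Z$. Iterate \eqref{dec} with $s=\rho^2$. There are at most $\ell^{2\ka_2}$ steps, so
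\[
h_t=P_tf+\sum_jP_{t-j\rho^2}\xi_j+O_{L^2}(\ell^{1/2-\ka_1}).
\]
The $\xi_j$ are martingale differences. By (V), their conditional covariance is $b_rQ_{\rho^2}+O(\ell^{1-\ka_1})$. By (C) at scale $\rho$, they are bounded by $3\rho^\gamma$ w.o.p. The field $\mc Z$ has the same representation, with no error, in terms of independent Gaussian fields of covariance $b_rQ_{\rho^2}$.

Following Lindeberg, replace the $\xi_j$ by these Gaussian fields one at a time, from the last to the first, and expand $\Psi$ to third order. The first order terms vanish. For each coordinate, the second moments of the increments sum to $O(\ell)$, so their third moments sum to $O(\rho^\gamma\ell)$. The total error is at most
\[
C\ell^{90\ka_3}\big\{\ell^{-1/2}\rho^\alpha+\ell^{-\ka_1}+\ell^{2\ka_2-\ka_1}+\ell^{-1/2}\rho^\gamma\big\}\le\ell^{-\ka_2/3}.\qedhere
\]
\end{proof}

A local function may vary on a scale far below the accuracy of Lemma \ref{clt}. Merging removes this obstacle.

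\begin{lemma}\label{smooth}
Let $F$ be local. There is a function $\widetilde G$, with $|\widetilde G|\le1$, which depends only on the increments of its argument in $[-8\La,8\La]$, such that
\[
F_t(x)=\E\widetilde G(\tau_x\mc Z_t)+O(\ell^{-\ka_3/2})
\]
for all $f,t,x$. If $F$ is odd, we can take $\widetilde G\circ\mathsf S=-\widetilde G$.
\end{lemma}

\begin{proof}
For $[g]\le2\omega_\ell$ let $G(g)=\E F(\hat h^g_{r^2})$. Suppose that the oscillation of $g-g'$ on $[-8\La,8\La]$ is at most $r^{1/2-\ka_3}/2$. After a vertical translation, apply (M) at scale $r$ to $g\wedge g'$ and $g\vee g'$, on $C\La/r$ intervals. The trajectories agree on $[-4\La,4\La]$ at time $r^2$, except with probability $o(\ell^{-\ka_3/2})$. Since $F$ is local,
\begin{equation}\label{Gcont}
|G(g)-G(g')|\le\ell^{-\ka_3/2}.
\end{equation}
The same comparison, after a restart at time $t$, gives $F_t(x)=\E G(\tau_x\hat h_t)+O(\ell^{-\ka_3/2})$.

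Let $\Pi g=(g(x_i)-g(0))_i$, where $(x_i)$ is a symmetric grid of mesh $r^{1-4\ka_3}$ in $[-8\La,8\La]$. Let $\eta=r^{1/2-2\ka_3}$. By the H\"older bound, $|\Pi g-\Pi g'|_\infty\le2\eta$ implies \eqref{Gcont}. For a vector $z$, let $G_1(z)$ be the supremum of $G(g)$ over $|\Pi g-z|_\infty<\eta$, or $0$ if there is no such $g$. Convolve $G_1$ with a smooth product kernel supported in $|z|_\infty<\eta$, and compose with $\Pi$. The resulting function $\widetilde G$ is within $\ell^{-\ka_3/2}$ of $G$, and it satisfies the hypotheses of Lemma \ref{clt}. As $|h_t-\hat h_t|\le\ell^{1/10}$ w.o.p., that lemma gives the first claim.

The symmetry $\mathsf S$ preserves the law of the marks. It sends $\chi_g$ to a configuration between $\chi_{\mathsf Sg}$ and $\chi_{\mathsf Sg+2}$, and $H^\pm$ to $\mathsf SH^\mp$. Hence, if $F$ is odd, $G\circ\mathsf S=-G+O(\ell^{-\ka_3/2})$. We may then replace $\widetilde G$ by $(\widetilde G-\widetilde G\circ\mathsf S)/2$.
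\end{proof}

\begin{proof}[Proof of Theorem \ref{BG}]
The error in Lemma \ref{smooth} is much smaller than $M^{-2}$, and we omit it. For $s\ge r^2$ and $u\colon\Z\to\R$, let
\[
\Gamma_s(u)=\E\widetilde G(u+\mc N_s),\qquad\|u\|=\La^{3/2}r^{-1}\max_{|x|\le8\La}|\nabla u(x)| .
\]
The spectral density of $\mc N_s$ at frequency $k$ is at least $c/(k^2+s^{-1})$. So the squared Cameron-Martin norm of a function $\tilde u$ is at most $C\sum_x\{|\nabla\tilde u|^2+s^{-1}\tilde u^2\}$. Take $\tilde u=u-u(0)$ on $[-8\La,8\La]$, and bring it linearly to zero over a further distance $\La$. Its Cameron-Martin norm is at most $C\|u\|$, and $\Gamma_s(u)=\Gamma_s(\tilde u)$. Since $|\widetilde G|\le1$, differentiation of the Cameron-Martin formula gives, at every point,
\begin{equation}\label{CM}
|D\Gamma_s[u_1]|\le C\|u_1\|,\qquad|D^2\Gamma_s[u_1,u_2]|\le C\|u_1\|\,\|u_2\| .
\end{equation}

For $r^2\le s\le t$, the Markov property gives $\E\widetilde G(\tau_x\mc Z_t)=\E\Gamma_s(u)$ with $u=\tau_xP_s\mc Z_{t-s}$. By the heat kernel bounds, w.o.p. $|\nabla^ku|\le\ell^{2\ka_5}s^{1/4-k/2}$ for $k=1,2,3$. Let $u_o$ and $u_e$ be the odd and even parts of $u$, and let $j=s/r^2$. Then
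\begin{gather*}
\|u\|\le\ell^{3\ka_5}j^{-1/4},\qquad\|u_e\|\le\ell^{3\ka_5}j^{-3/4},\\
\|u_e-\Delta u(0)\,x^2/2\|\le\ell^{3\ka_5}j^{-5/4}.
\end{gather*}
The choice $s=m^2r^2$ proves \eqref{bg1}, with $\bar F=\Gamma_s(0)$.

Let $F$ be odd. Since $\mathsf Su_o=u_o$ and $\mathsf S$ preserves the law of $\mc N_s$, we have $\Gamma_s(u_o)=0$. The choice $s=t$ and \eqref{CM} prove \eqref{bg3}. For $s=m^2r^2$, put $\lambda=D\Gamma_s(0)[x^2/2]$. Then $|\lambda|\le C\La^{5/2}/r$, and
\[
\Gamma_s(u)=D\Gamma_s(0)[u_e]+O(\|u\|\,\|u_e\|)=\lambda\,\Delta u(0)+O(\ell^{6\ka_5}m^{-2}).
\]
As $\E\Delta u(0)=\Delta P_tf(x)$, this proves \eqref{bg2}.
\end{proof}

\subsection*{The new constants}
We apply Theorem \ref{BG} to the errors themselves. Let $\delta=r^{1/2-2\ka_1}$ and $\delta'=r^{1-\ka_1}$. For $|z|\le3\La$, set
\[
F(g)=\mf e_{r^2}(g)(0)/\delta,\qquad F^z(g)=\mf v_{r^2}(g)(0,z)/\delta' .
\]
They are bounded by one, by (D) and (V) at scale $r$.

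To see that they are local, let $g,g'$ be as in the definition. After a vertical translation, $|g-g'|\le d$ on $[-4\La,4\La]$ for an even $d\le2\ell^{1/9}$. By (L), we may replace $g'$ by $(g-d)\vee(g'\wedge(g+d))$. By \eqref{L2}, the heights then differ by at most $\ell^{1/3}$ in $L^2$. So the errors $\mf e$ differ by $O(\ell^{1/3})$ and the errors $\mf v$ by $O(\ell^{1/3+\gamma})$, which suffices. The same bounds cover the vertical offset in a translation from column $0$ to column $x$.

The function $F$ is odd, by the symmetry $\mathsf S$ and Proposition \ref{thin}. For $|z|>3\La$, the error $\mf v_{r^2}(g)(0,z)$ is negligible by Lemma \ref{loc}.

\begin{proposition}\label{pDV}
Let $\lambda$ and $\bar F^z$ be the constants given by Theorem \ref{BG} for $F$ and $F^z$. Estimates {\rm(D)} and {\rm(V)} hold at scale $\ell$ with
\[
a_\ell=a_r+\delta\lambda r^{-2},\qquad b_\ell=b_r+\delta'r^{-2}\sum_{|z|\le3\La}\bar F^z .
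\]
\end{proposition}

\begin{proof}
Note that
\begin{equation}\label{incr}
|a_\ell-a_r|\le r^{-2\ka_1}\ell^{\ka_5},\qquad|b_\ell-b_r|\le Cr^{-\ka_1+\ka_{10}} .
\end{equation}
Write $t=t_0+nr^2$ with $0\le t_0<r^2$, and let $t_j=t_0+jr^2$. Iterating \eqref{dec},
\[
\E h_t=P_tf+\delta\sum_{j=2}^{n-1}P_{t-t_{j+1}}F_{t_{j-1}}+O(\delta).
\]
For $j>m^2$ we use \eqref{bg2}. For $2\le j\le m^2$, both $F_{t_{j-1}}$ and $\lambda\Delta P_{t_{j-1}}f$ are $O(\ell^{3\ka_5}j^{-3/4})$, by \eqref{bg3} and the heat kernel bounds. Therefore
\[
\E h_t=P_tf+(n-2)_+\,\delta\lambda\,\Delta P_{t-2r^2}f+O\big(\delta\ell^{6\ka_5}(m^{1/2}+M^2m^{-2})\big).
\]
The second term is $(a_\ell-a_r)\{t\Delta P_tf+O(r^\alpha)\}$. On the other hand,
\[
P^{a_\ell}_tf=P_tf+(a_\ell-a_r)\,t\Delta P_tf+O(|a_\ell-a_r|^2\ell^\alpha).
\]
By \eqref{incr}, $|\E h_t-P^{a_\ell}_tf|\le C\delta\ell^{6\ka_5}M^{2/5}$. This is less than $\delta M^{1/2-2\ka_1}=\ell^{1/2-2\ka_1}$, which proves (D).

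We turn to (V). In the iteration of \eqref{dec}, the terms $\mf e$ and $\zeta$ add up to $O(M^2\delta)$ in $L^2$. They change the covariance by $O(M^2\delta\sqrt\ell)=o(\delta')$. The terms $\xi$ are orthogonal. Hence the covariance of $h_t$ is
\[
b_rQ_t+\sum_{j=1}^{n-2}(P_{t-t_{j+1}}\otimes P_{t-t_{j+1}})\,\E\mf v_{r^2}(\hat h_{t_j})+O(\delta').
\]
The kernel $P_{kr^2}\otimes P_{kr^2}$ gives mass at most $C\ell^{\ka_{10}}k^{-1/2}$ to the band $|x-x'|\le3\La$. In this band, replace $\E\mf v_{r^2}(\hat h_{t_j})(x,x+z)$ by $\delta'\bar F^z$. The terms $j\le m^2$ produce an error $O(\delta'\ell^{\ka_{10}}m)$. By \eqref{bg1}, the others produce an error $O(\delta'\ell^{4\ka_5}Mm^{-1/2})$. At $(x,x')$ the sum becomes
\[
\delta'\sum_{|z|\le3\La}\bar F^z\sum_{k=1}^{n-2}p_{2kr^2}(x-x'+z)=(b_\ell-b_r)\,Q_t(x-x')+O(\delta'\ell^{\ka_5}).
\]
Here we used $|\nabla p_{2kr^2}|\le C/(kr^2)$ and compared the sum over $k$ with an integral. Replacing $a_r$ by $a_\ell$ in $Q_t$ costs $C\ell|a_\ell-a_r|=o(\delta')$. The total error is at most $C\delta'\ell^{4\ka_5}M^{4/5}$, which is less than $\delta'M^{1-\ka_1}=\ell^{1-\ka_1}$.
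\end{proof}

\subsection*{Conclusion}

\begin{proof}[Proof of Theorem \ref{ind}]
Sum \eqref{incr} along the scales $\ell,\ \ell^{1-\ka_4},\ \ell^{(1-\ka_4)^2},\dots$, down to the initial range. This gives
\begin{equation}\label{close}
|a_\ell-\tfrac12|+|b_\ell-(1-\theta^2)|\le C\ell_0^{-\ka_1/2}.
\end{equation}
So the constants stay in the stated intervals.

Let $\ell^{1-\ka_2}\le\ell'\le\ell$. Apply (D) and (V) at both scales, at time $t=\ell'^2$ and column $0$, to $f(x)=\sqrt{\ell'}\cos(x/\ell')$. We obtain
\begin{equation}\label{cauchy}
|a_\ell-a_{\ell'}|\le\ell^{-\ka_1},\qquad|b_\ell-b_{\ell'}|\le\ell^{-\ka_1/2}.
\end{equation}
In particular, using $a_\ell$ in Proposition \ref{pC} changes $P_tf$ by at most $C\ell^{\alpha-\ka_1}\le\ell^\gamma/2$. Thus (C) holds with $a_\ell$. The other six estimates are Propositions \ref{pB}, \ref{pH}, \ref{pL}, \ref{pM} and \ref{pDV}.
\end{proof}

\section{Proof of Theorems \ref{mt1}, \ref{mt2} and \ref{mt3}}\label{sec8}

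\begin{proof}[Proof of Theorem \ref{mt1}]
Estimate (B) now holds at every scale $\ell\ge\ell_0$. Hence \eqref{dyadic} is valid for all $w$, and $m_*\ge1/2$. More generally, for integers $n\ge\ell_0$,
\[
0\le\E[\sigma^+_n(0)]-m_*\le2\sum_{k\ge0}q_{2^kn}^{A^3}.
\]
This gives the rate of convergence, since $\E[\sigma^+_t(0)]$ is decreasing in $t$. Letting $\eps\to0$ and then $n\to\infty$ shows that $m_*\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
By \eqref{cauchy}, $a_\ell$ and $b_\ell$ converge to limits $a,b>0$. Their behavior as $\eps\to0$ follows from \eqref{close}, because $\ell_0$ can be taken arbitrarily large.

Fix a time horizon $T\ge1$ and let $\ell=N\sqrt T$. The initial profile satisfies $[f]\le CN^{-\ka_5}$, with $C$ depending on $Z_0$. So $f\in\mc H_\ell$ for large $N$, and Proposition \ref{thin} gives the bound on the width.

In a compact set of $(t,u)$, take a grid with mesh $N^{-2\ka_3}$ in time and $N^{-\ka_3}$ in space. By Proposition \ref{thin} and \eqref{move}, w.o.p. $H^\pm$ varies by at most $CN^{(1-\ka_3)\alpha}=o(\sqrt N)$ in each cell. The same is true of $\mc Z$. It is therefore enough to compare bounded functions of the rescaled grid values which are Lipschitz for the supremum norm. Mollify such a function at scale $N^{-\ka_3}$ in each coordinate. This changes it by $o(1)$, and Lemma \ref{clt} applies to the result. Hence $Z^{N,\pm}$ have the same limit as $N^{-1/2}\mc Z_{N^2t}(Nu)$. This Gaussian process is the finite difference approximation of the stated equation, with coefficients converging to $a,b$. It converges to $Z$ by convergence of its mean and covariance and by Kolmogorov's criterion.
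\end{proof}

\begin{proof}[Proof of Theorem \ref{mt3}]
We may assume that $n$ is large. Use the coordinates with $\theta=0$, and choose $\ell$ with $\ell^2/n=\ell^{1/2+\ka_6}$. Let $F_d(x)=d-x^2/(100n)$. Initially the set $\{\sigma_t\ne\sigma^-_t\}$ lies in $\{|y|\le F_d(x)\}$ with $d=2n$.

Suppose that this inclusion holds at some time, with $0\le d\le2n$. For $|x_0|\le20n$, the slope $\theta=F_d'(x_0)$ satisfies $|\theta|\le2/5$, and
\[
F_d(x)\le F_d(x_0)+\theta(x-x_0)-\frac{\min\{(x-x_0)^2,\ell^2\}}{100n}.
\]
The last term belongs to $\mc H_\ell$, and $P_{\ell^2}$ lowers its value at $x_0$ by at least $2c\ell^2/n$. Restart as in Lemma \ref{restart}, cleaning only above this barrier, and apply (C) with slope $\theta$. Since $\ell^\gamma\ll\ell^2/n$, after time $\ell^2$ the discrepancies in column $x_0$ lie below $F_d(x_0)-c\ell^2/n$. In the columns $|x|>20n$, the barriers for $x_0=\pm20n$ place them at negative heights.

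The reflected dynamics gives the symmetric bounds from below. So the inclusion holds with $d$ reduced by $c\ell^2/n$. After $Cn^2/\ell^2$ steps, $d$ is negative and there are no discrepancies left. The probability of a failure is at most a power of $n$ times $q_\ell^{A^2}$, and $\ell\ge n^{2/3}$. The statement for the opposite sign follows by applying $\mathsf S$.
\end{proof}

\appendix
\section{The zero temperature dynamics}

\begin{proposition}\label{base}
Let $\eps=0$, $a=1/2$ and $b=1-\theta^2$. For all large $\ell$, the estimates at scale $\ell$ hold with the failure probabilities, and the errors in {\rm(D)} and {\rm(V)}, divided by two.
\end{proposition}

Here $\sigma^\pm_t=\pm$, so (B) is trivial. In this appendix we use the height $z_1+z_2$, and we disregard events of probability at most $e^{-\ell^c}$.

\subsection*{Paths}
A \emph{path} is a function $U\colon\Z\to\Z$ with increments $s_x=U(x+1)-U(x)\in\{-1,1\}$ and with $x+U(x)$ odd. We identify it with the configuration which is $+1$ exactly below it. For $f\in\mc H_\ell$, $\chi_f$ is a path within distance $2$ of $f+\theta x$. Paths evolve into paths, each corner being flipped at rate $1/2$. Thus $(s_x)$ is a symmetric simple exclusion process, and
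\[
dU_t=\tfrac12\Delta U_t\,dt+d\mc M_t,\qquad d\langle\mc M(x),\mc M(x')\rangle_t=\mathbf 1_{x=x'}(1-s_{x-1}s_x)\,dt .
\]
Write $U_t=P_tU_0+N_t$, with $N_t=\int_0^tP_{t-s}\,d\mc M_s$. Apply Bernstein's inequality for martingales with bounded jumps. Everywhere and for all $t\le\ell^2$,
\begin{equation}\label{noise}
|N_t(x)|\le\ell^{1/2+\ka_{11}},\qquad|N_t(x)-N_t(x')|\le\ell^{\ka_{11}}|x-x'|^{1/2}.
\end{equation}
The truncation in $h$ changes the height by $O(1)$ in $L^2$. This proves (C) and (D).

For (V), note that $\E s_x(t)=\theta+O((1+t)^{(\alpha-1)/2})$ and $|\nabla\E s_x(t)|\le C(1+t)^{-1/2}$. The function $\Cov(s_x,s_{x'})$, $x<x'$, vanishes initially. It solves the equation of the two particle exclusion process with source $-\frac12\mathbf 1_{x'=x+1}(\nabla\E s_x)^2$. The distance between two exclusion particles is a reflected random walk, so they are adjacent at time $t$ with probability at most $C(1+t)^{-1/2}$. By Duhamel's formula, the covariance is $O((1+t)^{-1/2}\log(2+t))$. Hence $\E[1-s_{x-1}s_x]=1-\theta^2+O((1+t)^{-1/5})$, and the error in (V) is $O(\ell^{3/5})$.

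Let two paths coincide initially on $|x|\le X$, and use the same marks there. By comparison with their maximum and minimum, $\E|U_t-U'_t|$ is a subsolution of the heat equation in this interval. Its boundary values are $O(t)$. Consequently,
\begin{equation}\label{pathloc}
U_t(0)=U'_t(0)\ \text{ for all }t\le\ell^2,\qquad\text{if }X\ge\La_\ell/2 .
\end{equation}

For (M), cut off $g-f$ as in Proposition \ref{pM}, using \eqref{pathloc}. Let $V\le U$ be the two paths. The area $m_t=\sum_x(U_t-V_t)(x)$ is a martingale with jumps $\pm2$. By \eqref{noise}, $U$ has no straight piece of length $\ell^{\ka_{10}}$, and $U-V\le\ell^\gamma$. Each component of $\{U>V\}$ contains a corner of $U$. So $m_t$ jumps at rate at least $cm_t\ell^{-\gamma-\ka_{10}}$. The argument which led to \eqref{tau} now gives $\P[m_{\ell^2}>0]\le C\mu\ell^{\ka_9+2\ka_{10}}\log\ell$.

\subsection*{Healing}
Let $V\le\sigma\le U$, where $U,V$ are paths and $\sigma$ is arbitrary. A site is \emph{removable} if it lies just below a local maximum of $U$ and $\sigma=-1$ there, or just above a local minimum of $V$ and $\sigma=+1$ there. Flipping this corner of the path preserves $V\le\sigma\le U$ and reduces the area by $2$.

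\begin{lemma}\label{tip}
Let $\tau=\ell^{1/10}$. Suppose that $U=V$ on the $\sqrt\ell$ columns to the left of $X$, and that $U(X)>V(X)$. Suppose also that neither path has a straight piece of length $\ell^{1/30}$. With probability at least $c$, there is a removable site within distance $\sqrt\ell$ of column $X$ at some time in $[0,\tau]$.
\end{lemma}

\begin{proof}
Follow the leftmost of these columns in which $U>V$, and continue to call it $X$. It contains a single site $z$ between the paths. By symmetry, suppose that $\sigma(z)=-1$. Let $d\ge0$ be the number of consecutive up-steps of $U$ ending at $X-1$.

If $d=0$, then $U$ has a local minimum at $X-1$. The site above this minimum has three neighbors equal to $-1$ in $\sigma$, one of which is $z$. When $U$ flips there, $\sigma$ does not, and the site becomes removable. With probability at least $c$, this happens within unit time and before any other nearby update.

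Let $d\ge1$, and suppose that $z$ is not removable. Then $d$ decreases by one in two ways, each of rate $1/2$. The common local minimum at $X-1-d$ may flip. The local maximum of $V$ at $X-1$ may also flip; then $\sigma$ flips with it and $U$ does not, so $X$ decreases by one and the new site $z$ has spin $-1$. Similarly, $d$ increases by one in at most two ways, each of rate $1/2$. These are the flip of a common local maximum at $X-2-d$, and the flip of a local minimum of $V$ at $X$. If the spin at $z$ is $+1$ after some update, the last common step is an up-step, and we are in the mirror image of the case $d=0$.

Thus, until one of these favorable cases occurs, $d$ is dominated by a symmetric random walk started below $\ell^{1/30}$. This walk hits zero before time $\tau/2$ with probability at least $1/2$.
\end{proof}

Assume now the hypotheses of (H), and start $V,U$ from $\chi_f,\chi_g$. Let $\rho=\ell^{1-2\ka_8+6\ka_9}$. As in the first paragraph of the proof of Lemma \ref{attempt}, (M) and \eqref{pathloc} give a column $x_0\in[-\ell,\ell]$ such that $U=V$ on $[x_0-\rho,x_0+\rho]$ at time $\rho^2$.

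Divide $[\rho^2,\ell^2/2]$ into periods of length $\tau$. At the start of a period, let $X$ be the distance from $x_0$ to the nearest column in which $U>V$. During the period, remove the first removable site within $\sqrt\ell$ of that column, if there is one.

Each removal adds a term $\pm2p_{t-t_i}(\cdot-x_i)$ to the formula for $U_t$ or $V_t$. There is at most one removal per period. So the sum of these terms varies by $O(1+k\tau^{-1}\log\ell)$ over $k$ columns. Together with \eqref{noise}, this excludes straight pieces of length $\ell^{1/30}$. The paths lie between those without removals, so $U-V\le\ell^{0.6}$ within distance $\ell^{1.1}$ of $x_0$.

Let $\lambda=\ell^{-3/4}$, and let $\Psi_j$ be the value of
\[
\Psi=\sum_x(U-V)(x)\,e^{-\lambda|x-x_0|}
\]
at the start of period $j$. Then $\Psi_0\le e^{-\ell^{0.2}}$. Stop if $\Psi_j>e^{-\ell^{0.1}}$, or if the bounds of the previous paragraph fail. Before stopping, $X\ge\ell^{0.85}$, so Lemma \ref{tip} applies, up to a reflection. Between removals the drift of $\Psi$ is at most $C\lambda^2\Psi$. Hence
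\[
\E[\Psi_{j+1}\,|\,\text{past}]\le(1+C\lambda^2\tau)\,\Psi_j-c\,e^{-\lambda X}.
\]
If $X\le\ell^{1.05}$, then $\Psi_j\le C\ell^{0.6}\lambda^{-1}e^{-\lambda X}$. Otherwise $\Psi_j\le e^{-\ell^{0.29}}$. Since $\lambda^2\tau=\ell^{-1.4}$, in both cases
\[
\E[\Psi_{j+1}\,|\,\text{past}]\le(1-c\ell^{-1.35})\,\Psi_j+e^{-\ell^{0.29}} .
\]
By the maximal inequality for supermartingales, the probability of stopping is negligible. By Markov's inequality, $\Psi\le e^{-\ell^{0.28}}$ at time $\ell^2/2$. At that time, therefore, $U=V$ within distance $\ell^{1.03}$ of $x_0$.

From then on make no removals. By \eqref{pathloc}, $V=\sigma=U$ on $[-4\ell,4\ell]$ at time $\ell^2$. Moreover, $U_{\ell^2}$ is the sum of $P_{\ell^2/2}U_{\ell^2/2}$ and a term satisfying \eqref{noise}. Since $|U_{\ell^2/2}(x)-\theta x-f(0)|\le C(\ell+|x|)^\alpha$, the first summand has gradient $\theta+O(\ell^{\alpha-1})$ on this interval. So $U_{\ell^2}-\theta x$ varies by $O(\ell^{1/2-\ka_5/2})$ over $\ell^{1-3\ka_5/2}$ columns. This proves (H).

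It remains to prove (L). The argument just given shows that $\sigma$ becomes exactly a path. Apply it at scale $\ell^{1/3}$, around every column of the window, to both trajectories. At time $\ell^{2/3}$ both are paths, and by the speed bound they have coincided on $|x|\le\La_\ell/2$ up to this time. Now (L) follows from \eqref{pathloc}. This completes the proof of Proposition \ref{base}. \qed

\end{document}
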